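# Localization at all frequencies in a planar waveguide with random coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the operator $\mathcal A_\omega=\frac1b(-\operatorname{div}(a\nabla)+V)$ in a straight planar strip, with coefficients that are independent and identically distributed from cell to cell. Under a mild condition on the support of the distribution, we prove that almost surely the whole spectrum is pure point and all eigenfunctions decay exponentially. Exponential dynamical localization holds outside a closed countable set of energies. There is no restriction on the frequency, the width of the strip or the strength of the disorder. The coefficients may be discontinuous and the distribution may be Bernoulli. The theorem applies to the Anderson model on a continuous strip. It also applies to the double-contrast waveguide of Khrabustovskyi and Plum with arbitrarily small random errors. The proof uses quasiconformal maps and scattering operators in place of transfer matrices.

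## 1 Introduction

This paper concerns a question shared by the spectral theory of composites and the theory of random operators: which waves can be stopped by placing inclusions along a waveguide? The standard scalar model is
$$\mathcal A=\frac1b\bigl(-\operatorname{div}(a\nabla)+V\bigr)\quad\text{in }\Omega=\mathbb R\times(0,d).\tag{1.1}$$
It describes acoustic waves when $V=0$, and a quantum particle when $a=b=1$.

Khrabustovskyi and Plum [17] placed heavy discs with thin soft coatings periodically along a line in $\Omega$. They showed that a spectral gap opens if the period is small and the strip is narrow enough. Finer control of periodic media is now available: see [16] for the control of gap edges and [2] for a planar medium with infinitely many gaps. These results block frequencies that lie outside the spectrum. Disorder is expected to do much more. Since Thouless [23], physicists have held that a long disordered waveguide localizes every wave, however weak the disorder.

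We prove this prediction for a large class of operators (1.1). Informally, all waves are exponentially localized in each of the following models.

- The waveguide of [17], of any width and with any fixed period, in which the resonators have arbitrarily small random errors or are missing with arbitrarily small probability.
- The Anderson model on the strip, with a single-site potential of arbitrary sign and a bounded coupling distribution of infinite support.
- The Anderson–Bernoulli model on the strip, with couplings $0$ and $1$ and a single-site potential of one sign.

Localization at all energies is known on the line [14], including Bernoulli distributions [8, 9], and on lattice strips [19, 21]. These proofs use products of finite transfer matrices. A continuous strip has no such matrices, because the Cauchy problem along the strip is infinite-dimensional and ill-posed. The continuous strip is discussed as an open problem in the survey [6], which treats approximations with finitely many channels. The earlier results for partial differential operators that we know of concern spectral edges, as in [5, 18] for waveguides and [7, 12] for the whole space, or strong disorder.

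Our proof has three parts.

1. The scattering operators of all finite pieces of the waveguide form a precompact set. Here we adapt to the strip the method of Logunov, Malinnikova, Nadirashvili and Nazarov [20] for the Landis problem.
2. At all but countably many energies, the allowed cells can be assembled into almost perfect walls, and resonances between walls can be destroyed. These properties are analogous to pinching and twisting in [4]. The use of analytic reflection coefficients is inspired by [9], and one step follows the compact-group argument of Goldsheid and Margulis [13].
3. A variant of Gouëzel's pivoting technique [15] gives exponential decay at a fixed energy. We pass to all energies in the spirit of [10, 11].

Section 2 states the results, Section 3 proves the main theorem, and Section 4 returns to the waveguide of [17].

## 2 Setting of the problem and main result

### 2.1 The operator $\mathcal A_\omega$

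Put $Y_m=(m,m+1)\times(0,d)$ and let $\chi_m$ be its indicator function. On $\partial\Omega$ we impose either the Dirichlet or the Neumann condition.

Fix $M\ge1$ and $s_0\in(0,\frac12)$. A *cell* is a triple $\mathbf c=(a,b,V)$ of real measurable functions on $Y_0$ such that
$$M^{-1}\le a,b\le M,\qquad |V|\le M,\qquad a=1\ \text{ for }x_1\notin(s_0,1-s_0).$$
The set of cells carries the $L^1$ metric. The *empty cell* is $\mathbf c_0=(1,1,0)$.

Let $\omega=(\omega_m)_{m\in\mathbb Z}$ be independent random cells with a common law $\mathbb P_0$. Placing $\omega_m$ in $Y_m$ defines $a,b,V$ on $\Omega$. Let $\mathcal A_\omega$ be the self-adjoint operator in $L^2(\Omega,b\,dx)$ with the form
$$\int_\Omega\bigl(a|\nabla u|^2+V|u|^2\bigr)dx$$
on $H^1_0(\Omega)$ or $H^1(\Omega)$, respectively.

### 2.2 Assumptions on the disorder

**Definition 2.1.** Insert a single cell $(a,b,V)$ into the empty waveguide. The cell is *sign-definite* if there is a real $\lambda_*$, below the spectra of both the empty and the resulting waveguide, with the following property: the functions $a-1$ and $V-\lambda_*(b-1)$ are both nonnegative or both nonpositive, and they are not both zero.

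We assume one of two conditions.

**(H1)** The support of $\mathbb P_0$ contains $\mathbf c_0$ and a sign-definite cell $\mathbf c_1$.

**(H2)** For some cell $\mathbf c_1\ne\mathbf c_0$, the support of $\mathbb P_0$ contains infinitely many of the cells $\mathbf c_\theta=(1-\theta)\mathbf c_0+\theta\mathbf c_1$, $\theta\in[0,1]$.

The rest of the support is arbitrary.

### 2.3 The main results

**Theorem 2.1.** *Assume (H1) or (H2). Almost surely, $\mathcal A_\omega$ has pure point spectrum and all its eigenfunctions decay exponentially in $|x_1|$.*

*Moreover, there is a non-random closed countable set $\mathcal E\subset\mathbb R$ such that, for every compact $J\subset\mathbb R\setminus\mathcal E$, there are $C,c>0$ with*
$$\mathbb E\sup_{|f|\le 1_J}\|\chi_m f(\mathcal A_\omega)\chi_n\|\le Ce^{-c|m-n|},\qquad m,n\in\mathbb Z.\tag{2.1}$$
*The supremum is over Borel functions.*

**Corollary 2.1.** *Let $d\in\mathbb N$, and let $v\ne0$ be a bounded real function supported in $[0,1]^2$. Let $\omega_{m,k}$ be bounded, non-constant i.i.d. real random variables. The conclusions of Theorem 2.1 hold for*
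$$-\Delta+\sum_{m\in\mathbb Z}\sum_{k=0}^{d-1}\omega_{m,k}\,v(x-(m,k))$$
*in each of the following cases:*

1. *the law of $\omega_{m,k}$ has infinite support;*
2. *$v\ge0$ and this support contains $0$;*
3. *$v$ is the indicator function of $[0,1]^2$.*

*Proof.* Consider cells in which all $d$ couplings are equal. In case 1, infinitely many points of the support have the same sign, which gives (H2). Case 2 gives (H1). Case 3 reduces to case 2 by subtracting a constant from the operator. ∎

**Remark 2.1.** Some assumption beyond randomness is necessary. Take Neumann conditions, $V=0$, and $a=1/b$ depending only on $x_1$. On functions of $x_1$, the operator is the free one in the variable $\int b\,dx_1$, so it has absolutely continuous spectrum. We do not claim that (H1) and (H2) are optimal. In particular, a general finitely supported law that omits the empty cell is not covered.

## 3 Proof of Theorem 2.1

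### 3.1 Preliminaries

We use the Caccioppoli and Harnack inequalities, local boundedness and continuity of weak solutions, and Gaussian upper bounds for heat kernels. We also use planar unique continuation [1]: a solution of $-\operatorname{div}(a\nabla u)+qu=0$ in a planar domain, with $a>0$ and $a,1/a,q$ bounded and real, is zero if it vanishes on an open subset. In particular, a solution with zero Cauchy data on a cross-section is zero.

Let $\mu_1<\mu_2<\dots$ be the eigenvalues of $-d^2/dx_2^2$ on $(0,d)$ with the chosen boundary condition, and let $e_j$ be real orthonormal eigenfunctions. Fix a real $\lambda_0\notin\{\mu_j\}$ and put
$$\kappa_j=|\mu_j-\lambda_0|^{1/2},\qquad \kappa=\operatorname{diag}(\kappa_j),\qquad N=\#\{j:\mu_j<\lambda_0\}.$$
Unless stated otherwise, $\lambda$ is real and $|\lambda-\lambda_0|\le1$. Constants are uniform in such $\lambda$ and in the configuration of cells.

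A *word* of length $\ell\ge1$ is a sequence of $\ell$ cells. It defines coefficients on $\Omega_\ell=(0,\ell)\times(0,d)$. A *solution* on the word is a weak solution $u\in H^1(\Omega_\ell)$ of
$$-\operatorname{div}(a\nabla u)+qu=0,\qquad q=V-\lambda b,$$
satisfying the lateral boundary condition. Nothing is imposed at the two ends.

Put $u_j(x_1)=\int_0^d ue_j\,dx_2$. We encode the Cauchy data at an integer $m$ by the *amplitudes*
$$\xi^\pm(m)=\bigl(\kappa_j^{1/2}u_j(m)\mp i\kappa_j^{-1/2}u_j'(m)\bigr)_j\in\ell^2 .$$
By Green's formula, the *flux* $\|\xi^+\|^2-\|\xi^-\|^2$ does not depend on $m$. The same holds for the bilinear Wronskian $\xi_u^+\cdot\xi_v^--\xi_u^-\cdot\xi_v^+$ of two solutions.

Consider the problem with prescribed *incoming* amplitudes $\xi^+(0),\xi^-(\ell)$. It satisfies a Gårding inequality, so it is Fredholm of index zero. Conservation of flux and unique continuation give uniqueness. We may therefore define the scattering operator
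$$S_w(\lambda)=\begin{pmatrix}r&t'\\ t&r'\end{pmatrix}:\ \binom{\xi^+(0)}{\xi^-(\ell)}\longmapsto\binom{\xi^-(0)}{\xi^+(\ell)}.$$
It is isometric and equals its transpose, so it is unitary. We abbreviate $S_w=S_w(\lambda_0)$.

### 3.2 Compactness of the scattering operators

**Lemma 3.1.** *Every solution on a word of length $\ell$ satisfies*
$$\|u\|_{H^1(Y_m)}\le C^{\min(m+1,\,\ell-m)}\bigl(\|\xi^+(0)\|+\|\xi^-(\ell)\|\bigr),\qquad 0\le m<\ell .$$

*Proof.* By unitarity we may replace the incoming amplitudes by the norm $\mathcal D$ of the full Cauchy data at both ends. We may then assume that $u$ is real and nonzero. By reflection, extend $u$ to a $2d$-periodic solution in $(0,\ell)\times\mathbb R$.

Put $s=s_0/8$ and $\Pi_n=\{ns<x_1<\ell-ns\}$. Let $\mathcal N_h$ be the $L^2$ norm of $u$ on the part of $\Omega_\ell$ within distance $h$ of the two ends. Following the scheme of [20], we first prove
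$$|u(x)|\le C^{1+\min(x_1,\,\ell-x_1)}\mathcal N_{4s},\qquad x\in\overline{\Pi}_2.\tag{3.1}$$

*Step 1: removing the potential.* Let $\delta(x)$ be the distance from $x$ to the zero set of $u$. Fix a small $\rho\ll\min(s,d)$ and put
$$U=\{x\in\Pi_1:\delta(x)<\rho\},\qquad G=U\cap\{u\ne0\}.$$
By the maximum principle on small discs and Harnack's inequality, every circle of radius at most $2\rho$ about a zero near $\Pi_1$ meets the zero set. Poincaré's inequality on these circles shows that the Dirichlet operator $A_G=-\operatorname{div}(a\nabla)$ on $G$ is at least $c\rho^{-2}$.

Its heat kernel is thus bounded both by $Ct^{-1}e^{-c|x-y|^2/t}$ and by $Ct^{-1}e^{-ct/\rho^2}$. Integrating the geometric mean of these bounds gives $\|A_G^{-1}\|_{L^\infty\to L^\infty}\le C\rho^2$.

For small $\rho$, a Neumann series now gives a periodic $\varphi$ that solves the equation in $G$, with $|\varphi-1|\le\frac12$ and $\varphi-1\in H_0^1(G)$ modulo the period. Set $\varphi=1$ outside $G$. If $\zeta\in C_0^\infty(U)$, then $u\zeta\in H_0^1(G)$. Test the equation for $\varphi$ with $u\zeta$, test the equation for $u$ with $\varphi\zeta$, and subtract. For $f=u/\varphi$ we obtain
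$$\operatorname{div}(a\varphi^2\nabla f)=0\quad\text{in }U.$$

*Step 2: change of variables.* Consider the periodic Beltrami coefficient
$$\frac{1-a\varphi^2}{1+a\varphi^2}\cdot\frac{f_{x_1}+if_{x_2}}{f_{x_1}-if_{x_2}},$$
taken to be zero outside $U$ and where $\nabla f=0$. By the measurable Riemann mapping theorem and Stoilow factorization [3], there is a quasiconformal $\Psi:\mathbb C\to\mathbb C$ with this coefficient, and $h=f\circ\Psi^{-1}$ is harmonic in $\Psi(U)$.

By periodicity we can normalize $\Psi(z+2di)=\Psi(z)+2di$. Quasisymmetry [3] then gives moduli of continuity for $\Psi$ and $\Psi^{-1}$ that depend only on $M$ and $d$. Fix $\tau>0$ such that $\overline{B(\Psi(x),\tau)}\subset\Psi(B(x,\rho/8))$ for all $x$.

Write $\tilde u=u\circ\Psi^{-1}$. On $\Psi(\overline\Pi_2)$ define
$$\Phi=\begin{cases}\max\bigl(|\tilde u|,\tfrac\tau4|\nabla h|\bigr)&\text{where }\delta\circ\Psi^{-1}<\rho/2,\\ |\tilde u|&\text{elsewhere.}\end{cases}$$
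Where $\rho/4\le\delta\circ\Psi^{-1}\le3\rho/4$, the gradient estimate for positive harmonic functions gives $\frac\tau4|\nabla h|\le|\tilde u|$. Hence $\Phi$ is continuous.

*Step 3: a maximum principle.* Let $k$ be a large constant. Among the maximum points of $e^{k\operatorname{Re}z}\Phi(z)$, choose $z_0=\Psi(x_0)$ with largest real part. Suppose that $x_0\in\Pi_3$. There are three cases.

- If $\Phi(z_0)>|\tilde u(z_0)|$, the holomorphic function $e^{kz}\partial_zh$ has a local maximum of its modulus at $z_0$. It is locally constant, which contradicts the choice of $z_0$.
- If $\Phi(z_0)=|\tilde u(z_0)|$ and $\delta(x_0)\ge\rho/4$, Harnack's inequality gives $c\Phi(z_0)\le|\tilde u(z_0+\tau)|\le e^{-k\tau}\Phi(z_0)$. This is false for large $k$.
- If $\Phi(z_0)=|\tilde u(z_0)|$ and $\delta(x_0)<\rho/4$, integration of $\nabla h$ along $[z_0,z_0+\tau]$ gives
$$\tfrac23\Phi(z_0)\le|h(z_0)|\le\Bigl(2e^{-k\tau}+\frac4{k\tau}\Bigr)\Phi(z_0).$$
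This is also false for large $k$.

Thus $x_0\notin\Pi_3$, and interior estimates give $\Phi(z_0)\le C\mathcal N_{4s}$. The map $\Psi$ preserves the two ends of the cylinder $\mathbb C/2di\mathbb Z$, so the maximum of $\operatorname{Re}\Psi$ over $\{x_1\le\ell\}$ is attained on $\{x_1=\ell\}$. By uniform continuity,
$$\operatorname{Re}z_0-\operatorname{Re}\Psi(x)\le C(1+\ell-x_1).$$
Together with the mirror-image argument, this proves (3.1).

*Step 4: the ends.* For each $\eta>0$ we have $\mathcal N_{4s}\le\eta\mathcal N_{8s}+C_\eta\mathcal D$. Indeed, $a=1$ in both end zones. If the inequality failed, Caccioppoli's inequality, Rellich's theorem and weak-$*$ compactness of the potentials would give a nonzero solution of some equation $-\Delta u+qu=0$ with zero Cauchy data.

On the other hand, (3.1) gives $\mathcal N_{8s}\le C\mathcal N_{4s}$. Hence $\mathcal N_{8s}\le C\mathcal D$. Now (3.1) and Caccioppoli's inequality prove the lemma. ∎

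**Lemma 3.2.** *One has $\|\kappa(S_w(\lambda)+i)\|\le C$. The norm closure $\mathcal K$ of the set of all $S_w(\lambda)$ is compact, and $S+i$ is a compact operator for every $S\in\mathcal K$.*

*For fixed length $\ell$, the operator $S_w(\lambda)$ is norm continuous in $(w,\lambda)$, and*
$$\|S_w(\lambda)-S_w(\lambda')\|\le C^\ell|\lambda-\lambda'|.\tag{3.2}$$

*Proof.* Let $\zeta(x_1)$ be a cutoff equal to $1$ near $0$ and vanishing for $x_1\ge s_0$. For $j>N$ we have
$$(\zeta u_j)''-\kappa_j^2\zeta u_j=g_j,\qquad \sum_j\|g_j\|^2_{L^2}\le C\|u\|^2_{H^1(Y_0)}.$$
Integration against $e^{-\kappa_jx_1}$ gives $|u_j'(0)+\kappa_ju_j(0)|\le\kappa_j^{-1/2}\|g_j\|_{L^2}$. Also,
$$\xi_j^-(0)+i\xi_j^+(0)=(1+i)\kappa_j^{-1/2}\bigl(u_j'(0)+\kappa_ju_j(0)\bigr).$$
The right end is treated in the same way, so Lemma 3.1 gives the first bound. By symmetry, $(S_w(\lambda)+i)\kappa$ is uniformly bounded too. Thus $S_w(\lambda)+i$ is uniformly approximated by its truncations to finitely many modes. This proves both compactness assertions.

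By Green's formula, a matrix element of $S_w(\lambda)-S_{\tilde w}(\tilde\lambda)$ has modulus
$$2\Bigl|\int (a-\tilde a)\nabla u\cdot\nabla\tilde u+(q-\tilde q)u\tilde u\Bigr|,$$
where $u,\tilde u$ are the corresponding solutions. Lemma 3.1 now gives (3.2).

For fixed $(w,\lambda)$, the solutions $u$ with unit incoming data are precompact in $L^2$, and also in $H^1$ away from the ends. Bounded multipliers that tend to zero in measure tend to zero uniformly on compact subsets of $L^2$. Since $a=\tilde a$ near the ends, continuity follows. ∎

We need three constructions with these operators.

**Products.** Place $S_1,\dots,S_n\in\mathcal K$ side by side and identify the amplitudes at adjacent faces. By Lemma 3.2, the linear system for the internal amplitudes is a compact perturbation of a direct sum of invertible matrices $\left(\begin{smallmatrix}1&i\\ i&1\end{smallmatrix}\right)$. If this system is injective, the product $S_1\star\dots\star S_n$ is *defined*, and it depends analytically on the factors. For words it is always defined, and $S_v\star S_w=S_{vw}$.

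**Resonance.** Let $\mathcal Q$ be the set of contractions $Q$ on $\ell^2$ such that $Q+i$ is compact. For $Q,R\in\mathcal Q$ and $S\in\mathcal K$, call $(Q,S,R)$ *resonant* if $I-\operatorname{diag}(Q,R)S$ is not invertible. This operator is $2I$ plus a compact operator. For a word, resonance therefore means that some nonzero solution satisfies
$$\xi^+(0)=Q\xi^-(0),\qquad \xi^-(\ell)=R\xi^+(\ell).$$

**Transport of boundary conditions.** Along a word $w$, the condition $\xi^+(0)=Q\xi^-(0)$ becomes $\xi^+(\ell)=Q^w\xi^-(\ell)$, where
$$Q^w=r'+tQ(I-rQ)^{-1}t'\in\mathcal Q .$$
The inverse exists because $y=rQy$ forces $tQy=0$, and $t$ is injective by unique continuation. The map $Q\mapsto Q^w$ is continuous. A condition at the right end is transported to the left in the same way.

### 3.3 Reflection by a single cell

In this subsection $\lambda$ ranges over $\mathbb C$ with the half-lines $\mu_j-i[0,\infty)$ removed. Let $\nu_j=\sqrt{\mu_j-\lambda}$ be the branch that is positive for $\lambda<\mu_j$.

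Given a finitely supported sequence $f$, we seek a solution on one cell and a sequence $g$ such that
$$u_j(0)=f_j+g_j,\qquad u_j'(0)=\nu_j(g_j-f_j),\qquad u_j'(1)=-\nu_ju_j(1).\tag{3.3}$$
The weak formulation is
$$\mathfrak a[u,v]:=\int_{Y_0}(a\nabla u\cdot\nabla v+quv)+\sum_j\nu_j\bigl(u_j(0)v_j(0)+u_j(1)v_j(1)\bigr)=2\sum_j\nu_jf_jv_j(0).$$
This form is coercive for large negative $\lambda$, and changing $\lambda$ perturbs it compactly. By the analytic Fredholm theorem, (3.3) is uniquely solvable outside a discrete set, and $g=\hat r(\lambda)f$ with a meromorphic matrix $\hat r$.

Call a cell *reflecting* if no finite principal minor of $\hat r$ vanishes identically in $\lambda$, and the same holds for the mirror image of the cell.

**Lemma 3.3.** *A sign-definite cell is reflecting. If $\mathbf c_1\ne\mathbf c_0$, then $\mathbf c_\theta$ is reflecting for all but countably many $\theta\in[0,1]$.*

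*Proof.* Fix a finite index set $F$. Take a real $\lambda<\mu_1$ at which the forms $\mathfrak a^0,\mathfrak a^1$ of $\mathbf c_0$ and $\mathbf c_1=(a,b,V)$ are coercive. Use $\mathfrak a^0$ as a scalar product, and let $X$ be the self-adjoint operator representing $\mathfrak a^1-\mathfrak a^0$.

For $f\in\mathbb R^F$, the solution for the empty cell is $u_f=\sum f_je^{-\nu_jx_1}e_j$, with $g=0$. The solution for $\mathbf c_\theta$ is $(I+\theta X)^{-1}u_f$. Hence the matrix $\hat r$ of $\mathbf c_\theta$ satisfies
$$2\sum_{j\in F}\nu_j\tilde f_j(\hat rf)_j=-\theta\,\mathfrak a^0\bigl[X(I+\theta X)^{-1}u_f,\,u_{\tilde f}\bigr].\tag{3.4}$$
If $f\ne0$, both $u_f$ and $\nabla u_f$ are nonzero almost everywhere, by analyticity.

Suppose that $\mathbf c_1$ is sign-definite, and take $\lambda=\lambda_*$. Then $X$ is semidefinite and $Xu_f\ne0$ for $f\ne0$. So (3.4) is definite for $\theta=1$, and the minor indexed by $F$ is nonzero.

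Now let $\mathbf c_1\ne\mathbf c_0$ be arbitrary. We claim that $f\mapsto Xu_f$ is injective for some large negative $\lambda=-s^2$. Otherwise choose unit vectors $f$ in the kernels and write $u_f=e^{-sx_1}\phi_s$. Along a sequence $s\to\infty$, the functions $\phi_s$ converge in $C^\infty$ to a nonzero trigonometric polynomial $\phi(x_2)$. In the sense of distributions, $Xu_f=0$ gives
$$s\phi_s\partial_1a-\nabla a\cdot\nabla\phi_s+\bigl(V-s^2(a-b)\bigr)\phi_s=0 .$$
Dividing by $s^2$ and passing to the limit gives $a=b$. Dividing by $s$ then gives $\partial_1(a\phi)=0$. Thus $a=1$, because $a=1$ near the ends. Finally $V=0$, a contradiction.

At such a $\lambda$, the matrix of (3.4) is $-\theta(A-\theta B+O(\theta^2))$, with $A$ symmetric and $B$ positive definite. Diagonalizing $A$ and $B$ simultaneously shows that it is invertible for small $\theta>0$. By analyticity it is invertible for all but finitely many $\theta\in[0,1]$. There are countably many sets $F$, and the mirror image is treated in the same way. ∎

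Fix a reflecting cell $\mathbf c_*$. Under (H1) take $\mathbf c_*=\mathbf c_1$, and under (H2) take any reflecting $\mathbf c_\theta$.

Words in the letters $\mathbf c_0,\mathbf c_*$ are called *basic*, and we write these letters as $0$ and $*$. Words whose letters are cells $\mathbf c_\theta\in\operatorname{supp}\mathbb P_0$ are called *allowed*. Under (H1), basic words are allowed.

Call $\lambda_0\notin\{\mu_j\}$ *generic* if the following hold.

**(G1)** The numbers $2\pi,\kappa_1,\dots,\kappa_N$ are rationally independent.

**(G2)** For $\mathbf c_*$ and its mirror image, (3.3) is uniquely solvable at $\lambda_0$, and all finite principal minors of $\hat r(\lambda_0)$ are nonzero.

A nontrivial integer combination of the functions $\sqrt{\lambda-\mu_j}$ is analytic and non-constant. Together with Lemma 3.3, this shows that all but countably many $\lambda_0$ are generic.

From now on $\lambda_0$ is generic. By (G1), the powers of $D=\operatorname{diag}(e^{i\kappa_j})_{j\le N}$ are equidistributed in the torus $\mathbb T^N$ of diagonal unitary matrices.

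We multiply $f_j$ and $g_j$ by $2\kappa_j^{1/2}$, which leaves the principal minors of $\hat r$ unchanged. Then $f_j=\xi_j^+(0)$ and $g_j=\xi_j^-(0)$ for $j\le N$.

### 3.4 Destruction of resonances

In the empty waveguide, each index $j>N$ carries a growing mode, with $\xi_j^+=-i\xi_j^-$, and a decaying mode, with $\xi_j^+=i\xi_j^-$. These two lines are orthogonal.

For a finite set $F\subset\{j>N\}$, let $E_F$ be the diagonal operator with entries $i$ on $F$ and $-i$ at the other indices $j>N$. Call $Q\in\mathcal Q$ *trapping* if $Qy=iy$ for some $y\ne0$ supported in $\{j>N\}$. Since $Q-i$ is Fredholm, the non-trapping operators form an open subset of $\mathcal Q$.

**Lemma 3.4.** *For every $Q\in\mathcal Q$ there are a contraction $U$ on $\mathbb C^N$ and a finite set $F$ such that*
$$\|Q^{0^m}-(D^mUD^m\oplus E_F)\|\to0\quad\text{as }m\to\infty.$$
*If $Q$ is not trapping, then $F=\varnothing$.*

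*Proof.* Let $\mathcal L=\{(Qy,y):y\in\ell^2\}$, and let $\mathcal G$ be the closed span of the growing modes with $j>n$. For large $n>N$, the compression of $Q-i$ to $\{j>n\}$ is invertible. Hence $\mathcal L=\mathcal L'\oplus\mathcal L''$, where $\mathcal L'$ is the graph of a bounded operator $\mathcal G\to\mathcal G^\perp$, and $\mathcal L''\subset\mathcal G^\perp$ has dimension $n$.

Propagation through $m$ empty cells turns $\mathcal L'$ into the graph of an operator of norm $O(e^{-m(\kappa_{n+1}-\kappa_n)})$. The growth rates on $\mathcal G^\perp$ are
$$\kappa_n>\dots>\kappa_{N+1}>0>-\kappa_{N+1}>\cdots.$$
Each nonzero rate belongs to a single line, and rate zero belongs to the modes $j\le N$. Choose a basis of $\mathcal L''$ whose leading parts, ordered by these rates, are linearly independent. After propagation and normalization, each basis vector differs from its propagated leading part by $o(1)$.

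Consequently, the graphs of the contractions $(D^{-m}\oplus I)Q^{0^m}(D^{-m}\oplus I)$ converge, in the norm of their orthogonal projections, to the span of $\mathcal G$ and the leading parts. The limit is again the graph of a contraction. It must therefore contain exactly one of the two lines for each $j>N$, so it is the graph of some $U\oplus E_F$.

A decaying line occurs only if $\mathcal L$ contains a nonzero vector made entirely of decaying modes. In that case $Q$ is trapping. ∎

**Lemma 3.5.** *Let $\mathfrak m$ be a Borel probability measure on $\mathcal Q\times\mathcal Q$, and let $\delta>0$. There is a basic word $w$, and also an allowed word $w$, such that*
$$\mathfrak m\{(Q,R):(Q,S_w,R)\text{ is resonant}\}<\delta.\tag{3.5}$$

*Proof.* Fix $Q$ and take $U,F$ from Lemma 3.4. Suppose that $(ZUZ\oplus E_F)^w$ is trapping, where $Z\in\mathbb T^N$ and $w$ is the one-letter word $\mathbf c_*$. Then (3.3) has a nonzero solution for which $f$ is supported in $\{1,\dots,N\}\cup F$ and
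$$f|_{\le N}=ZUZ\,(\hat rf)|_{\le N},\qquad(\hat rf)|_F=0 .$$
By (G2), $f\ne0$. The determinant of this square system is a polynomial in the entries of $Z$. At $Z=0$ it equals the principal minor of $\hat r$ indexed by $F$, which is nonzero. Its zeros therefore form a closed null subset of $\mathbb T^N$.

By equidistribution, Lemma 3.4 and openness, $Q^{0^m*}$ is non-trapping for a set of $m$ of density one. The mirror-image statement holds for $R$ transported through ${*}0^n$.

Suppose both transported conditions are non-trapping, and consider $w=0^m{*}0^{2k}{*}0^n$. Transport both conditions to the middle of the central run of zeros, and call them $Q_k,R_k$. With $Z=D^k$, Lemma 3.4 gives
$$I-Q_kR_k=(I-ZU_1Z^2U_2Z)\oplus2I+o(1)$$
for some contractions $U_1,U_2$. The determinant of the first block is a polynomial equal to $1$ at $Z=0$. Hence $(Q,S_w,R)$ is non-resonant for a set of $k$ of density one.

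Averaging and dominated convergence let us choose first $m,n$ and then $k$ so that (3.5) holds. This gives a basic word.

Under (H2), replace the letters of this word one at a time by cells $\mathbf c_\theta\in\operatorname{supp}\mathbb P_0$. The scattering operator is analytic in $\theta$ near $[0,1]$. So a pair that is non-resonant for the old letter is resonant for only finitely many $\theta\in[0,1]$. By dominated convergence along a sequence of distinct allowed values of $\theta$, each replacement can be made while keeping (3.5). ∎

### 3.5 Construction of walls

Let $\mathcal S_{\rm b}$ and $\mathcal S_{\rm a}$ be the closures of $\{S_w\}$ over basic and allowed words, respectively. Both sets are compact and closed under products, whenever these are defined. A *wall* is an element of $\mathcal K$ with $t=t'=0$.

**Lemma 3.6.** *Both $\mathcal S_{\rm b}$ and $\mathcal S_{\rm a}$ contain a wall.*

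*Proof.* *Step 1: basic words.* Call an element *reduced* if it is the direct sum of a $2N\times2N$ matrix and the operator $-iI$ on the modes $j>N$.

For each $Z\in\mathbb T^N$, a subsequence of $S_{0^m}$ converges to the reduced element $T_Z$ whose finite blocks are $r=r'=0$ and $t=t'=Z$. If $N=0$, this is already a wall. By (G2), the product $\hat S=T_I\star S_{\mathbf c_*}\star T_I$ is defined. It is reduced, and its finite reflection block is $r_*=(\hat r_{jl})_{j,l\le N}$.

Choose a reduced $S\in\mathcal S_{\rm b}$ whose finite block $r$ has maximal Hilbert–Schmidt norm. The corresponding block of $S\star T_Z\star\hat S$ is
$$r(Z)=r+t^{\mathsf T}Zr_*Z\,(I-r'Zr_*Z)^{-1}t .$$
This product is defined for almost every $Z\in\mathbb T^N$. In the open unit polydisc, $r(Z)$ is holomorphic and contractive, by unitarity of $S$.

By Parseval's identity and maximality, all non-constant Taylor coefficients of $r(Z)$ vanish. The coefficient of $z_j^2$ is $\hat r_{jj}\,t_j^{\mathsf T}t_j$, where $t_j$ is the $j$-th row of $t$ and the product is an outer product. Since $\hat r_{jj}\ne0$, we get $t=0$. Thus $S$ is a wall.

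This proves the lemma under (H1). Assume (H2) from now on.

*Step 2: finite rank.* Fix an allowed letter $\mathbf c$ and consider solutions on $\mathbf c^\ell$ with $\xi^-(\ell)=0$. They satisfy
$$\xi^+(m+1)=(I-r'_{\mathbf c}R_m)^{-1}t_{\mathbf c}\,\xi^+(m),$$
where $R_m$ is the reflection block of the remaining word, or zero at the last step. By compactness of $\mathcal K$, these inverses have a common bound $C$. For exterior powers we obtain
$$\|{\wedge^k}t_{\mathbf c^\ell}\|\le\bigl(C^k\|{\wedge^k}t_{\mathbf c}\|\bigr)^\ell.$$
Since $t_{\mathbf c}$ is compact, the right side tends to zero as $\ell\to\infty$ when $k$ is large. So some element of $\mathcal S_{\rm a}$ has a transmission block $t$ of finite rank.

Choose $P\in\mathcal S_{\rm a}$ for which this rank $k$ is minimal, and suppose that $k\ge1$. By compactness, the $k$-th singular value of $t$ is bounded away from zero on $\mathcal S_{\rm a}$.

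*Step 3: an invariant norm.* By unitarity, $P$ is the orthogonal sum of two total reflections,
$$\ker t_P\to(\operatorname{ran}t_P')^\perp,\qquad\ker t'_P\to(\operatorname{ran}t_P)^\perp,$$
and a $2k\times2k$ unitary matrix. At either face, call the $2k$ components of $(\xi^+,\xi^-)$ that belong to this last summand the *active data*. The active data at the two faces determine each other, and they carry the whole flux.

Call a word $w$ *admissible* if $(r_P',S_w,r_P)$ is non-resonant. Equivalently, $P\star S_w\star P$ is defined. Its transmission block has the form $t_PXt_P$. If $w$ is also allowed, minimality shows that this block has the same kernel and range as $t_P$. The active data at the right faces of the two copies of $P$ are then related by an invertible matrix $g_w$. This matrix preserves the flux, so $|\det g_w|=1$.

For admissible allowed words, every product $P\star S_{w_1}\star P\star\dots\star S_{w_n}\star P$ is defined. Indeed, zero incoming amplitudes force zero outgoing amplitudes. All active data then vanish, and admissibility makes the remaining amplitudes vanish too.

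These products lie in $\mathcal S_{\rm a}$. The lower bound on the $k$-th singular value shows that all matrices $g_{w_n}\cdots g_{w_1}$ are uniformly bounded. Their closure is a compact semigroup of invertible matrices, hence a compact group. It preserves some Hilbert norm $|\cdot|_*$. Thus every admissible allowed word has the following property:

(I) *In $P\star S_w\star P$, the active data at the right faces of the two copies of $P$ have the same norm $|\cdot|_*$.*

*Step 4: contradiction.* Property (I) extends to every admissible word with letters $\mathbf c_\theta$, $\theta\in[0,1]$. To see this, use induction on the number of letters outside $\operatorname{supp}\mathbb P_0$, and vary the parameter of one such letter. The word stays admissible for all but finitely many $\theta$. For fixed incoming amplitudes, the difference of the two squared norms extends meromorphically to a neighbourhood of $[0,1]$. By (H2) it has infinitely many zeros in $[0,1]$, so it vanishes identically.

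Take basic words $w_n$ such that $S_{w_n}$ tends to a wall $W$. By Lemma 3.5, there are basic words $v,v'$ for which $(r_P',S_v,r_W)$ and $(r_W',S_{v'},r_P)$ are non-resonant. Then $vw_nv'$ is admissible for large $n$, and (I) passes to the limit $P\star S_v\star W\star S_{v'}\star P$.

Now send in a nonzero amplitude from $(\ker t_P)^\perp$ on the left, and nothing on the right. The active data of the first copy of $P$ are nonzero. Those of the second copy vanish, because $W$ is a wall. This contradicts (I), so $k=0$. ∎

Fix a wall $W\in\mathcal S_{\rm a}$. For allowed words $v,v'$, the product $S_v\star W\star S_{v'}$ is defined and has the form $\operatorname{diag}(R(v),Q(v'))$. Here $R(v)$ and $Q(v')$ are the transports of $r_W$ and $r_W'$.

**Lemma 3.7.** *For every $\delta>0$ there are $C_0$ and finitely supported probability measures $\pi,\pi'$ on allowed words such that, for all $S\in\mathcal K$,*
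$$(\pi\times\pi')\bigl\{(v,v'):\|(I-\operatorname{diag}(Q(v'),R(v))S)^{-1}\|>C_0\bigr\}\le\delta .$$
*A nonexistent inverse is assigned infinite norm.*

*Proof.* Let $\mathcal K'\subset\mathcal Q$ be compact. For allowed $v$ and $C>0$, consider the continuous functions
$$g_{v,C}(Q)=\min\bigl(1,\ C^{-1}\|(I-R(v)Q)^{-1}\|\bigr),\qquad Q\in\mathcal K'.$$
Some convex combination of them is less than $\delta/2$ everywhere. Otherwise the Hahn–Banach theorem gives a probability measure $\mathfrak m$ on $\mathcal K'$ with $\int g_{v,C}\,d\mathfrak m\ge\delta/2$ for all $v,C$. Letting $C\to\infty$ shows that $(Q,S_v,r_W)$ is resonant with $\mathfrak m$-probability at least $\delta/2$ for every allowed $v$. This contradicts Lemma 3.5.

Hence there are $\pi$ and $C$ such that
$$\pi\{v:\|(I-R(v)Q)^{-1}\|>C\}\le\delta/2\qquad\text{for all }Q\in\mathcal K'.\tag{3.6}$$

Apply the mirror image of (3.6) to the blocks $r$ of the elements of $\mathcal K$. We obtain $\pi'$ and $C'$ such that $\|(I-Q(v')r)^{-1}\|\le C'$ with $\pi'$-probability at least $1-\delta/2$. When this bound holds, the Schur complement in $I-\operatorname{diag}(Q(v'),R(v))S$ is $I-R(v)\tilde Q$, where
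$$\tilde Q=r'+t\,(I-Q(v')r)^{-1}Q(v')\,t' .$$
These operators $\tilde Q$ form a compact subset of $\mathcal Q$. Apply (3.6) to that set. ∎

### 3.6 Exponential decay near a fixed energy

Let $\Lambda_L(m)=(m-L,m+L+1)\times(0,d)$. Call this box *$(\gamma,\lambda)$-regular* if every solution on it at energy $\lambda$ satisfies
$$\|u\|_{L^2(Y_m)}\le e^{-\gamma L}\|u\|_{L^2(\Lambda_L(m))}.$$

**Proposition 3.1.** *There are a closed interval $J_0$ with $\lambda_0$ in its interior and $\gamma>0$ with the following property. For every $\varepsilon>0$ there are $c_\varepsilon,L_\varepsilon>0$ such that, for all $\lambda\in J_0$ and $L\ge L_\varepsilon$,*
$$\mathbb P\bigl\{\Lambda_L(0)\text{ is }(\gamma,\lambda')\text{-regular for all }\lambda'\in J_0\text{ with }|\lambda'-\lambda|\le e^{-\varepsilon L}\bigr\}\ge1-e^{-c_\varepsilon L}.$$

*Proof.* *Step 1: gates.* Apply Lemma 3.7 with $\delta=6^{-4}$, and put $\eta=1/(10C_0)$. Choose an allowed word $B$ with $S_B$ sufficiently close to $W$. By continuity, there are $J_0$ and neighbourhoods $\mathcal U(v,v')$ of the finitely many words $vBv'$ such that
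$$\|S_w(\lambda)-\operatorname{diag}(R(v),Q(v'))\|\le\eta\qquad\text{for }w\in\mathcal U(v,v'),\ \lambda\in J_0 .\tag{3.7}$$
Each neighbourhood has positive probability.

A *gate* is a random word obtained by choosing $(v,v')$ according to $\pi\times\pi'$, and then choosing i.i.d. cells conditioned to form a word in $\mathcal U(v,v')$. A gate followed by independent cells has a bounded density $H$ with respect to $\mathbb P_0^{\otimes\mathbb N}$. This density depends only on the first $\ell_0$ cells, for some $\ell_0$.

Choose $p\in(0,1)$ with $pH\le1$. A *filler* is a word of length $\ell_0$ with density $(1-pH)/(1-p)$. A *block* is a gate with probability $p$ and a filler otherwise, followed in either case by one independent cell.

A block followed by independent cells has law $\mathbb P_0^{\otimes\mathbb N}$. We may therefore generate the medium, starting from the left end of the box, by concatenating independent blocks. We use the first $2L$ blocks, which cover the box.

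*Step 2: deleting resonant pairs.* Number the gates from left to right. Call a pair $i<j$ *bad* if
$$\|(I-\operatorname{diag}(Q(v_i'),R(v_j))S)^{-1}\|>C_0,$$
where $S$ is the scattering operator at energy $\lambda$ of the word strictly between the two gates.

As long as two neighbours in the current list of gates form a bad pair, delete both from the list. The medium itself is not changed. At the end, no two consecutive surviving gates form a bad pair. The deleted pairs form a non-crossing matching, and no deleted pair encloses a survivor.

Condition on which blocks are gates. A given non-crossing matching with $k$ pairs consists entirely of bad pairs with probability at most $\delta^k$. Indeed, the two gates of an outermost pair do not enter the conditions for the other pairs. Lemma 3.7 therefore applies conditionally on everything else, and we use induction on $k$.

There are at most $3^g$ non-crossing partial matchings on $g$ points. So a given run of $g$ gates carries such a matching with at least $g/4$ pairs, all bad, with probability at most $3^g\delta^{g/4}=2^{-g}$.

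Fix a small $\varepsilon'>0$. By the last estimate and the Chernoff bound, the following hold outside an event of probability $CL^2e^{-c\varepsilon'L}$.

- Every run of $n\ge\varepsilon'L$ blocks contains at least $pn/2$ gates.
- No run of $g\ge p\varepsilon'L/2$ gates carries a non-crossing matching of at least $g/4$ bad pairs.

Then every run of $n\ge\varepsilon'L$ blocks contains at least $pn/4$ survivors. Otherwise more than half of its gates are deleted. Extend the run in both directions through deleted gates, stopping before the next survivor or at the end of the list. The deleted gates of the extended run are matched among themselves, which contradicts the second property.

Call the word between two consecutive survivors a *cavity*. Every cavity has length at most $C\varepsilon'L$. The box contains at least $cL$ cavities on each side of $Y_0$. Here $C$ and $c$ do not depend on $\varepsilon'$.

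*Step 3: decay.* Let $u$ be a solution at $\lambda'\in J_0$, where $|\lambda'-\lambda|\le e^{-\varepsilon L}$. If $\varepsilon'$ is small enough and $L$ is large, (3.2) shows that the scattering operators of each cavity at $\lambda$ and $\lambda'$ differ by at most $\eta$.

Let $d_l$ be the norm of the amplitudes entering the $l$-th cavity. It equals the norm of those leaving it. Apply (3.7) to the two adjacent gates, and use that they do not form a bad pair. This gives
$$d_l\le5C_0\eta\max(d_{l-1},d_l,d_{l+1}),\qquad\text{hence}\qquad d_l\le\tfrac12\max(d_{l-1},d_{l+1}).$$

By Caccioppoli's inequality, $d_l\le C\|u\|_{L^2(\Lambda_L(0))}$ for cavities strictly inside the box. Iteration gives $d_l\le C2^{-cL}\|u\|_{L^2(\Lambda_L(0))}$ for the cavities nearest to $Y_0$. Apply Lemma 3.1 to the cavity or gate containing $Y_0$:
$$\|u\|_{L^2(Y_0)}\le Ce^{C\varepsilon'L}\,2^{-cL}\|u\|_{L^2(\Lambda_L(0))}.$$
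For small $\varepsilon'$ this proves the proposition, with $\gamma$ independent of $\varepsilon$. ∎

### 3.7 End of the proof

Let $\mathcal A_\Lambda$ be the operator on a box $\Lambda$ with Dirichlet conditions at its ends. Let $\psi_k$ be its orthonormal eigenfunctions, with eigenvalues $\lambda_k$. The heat kernel bound gives
$$\sum_{\lambda_k\le\lambda_0+2}\|\chi_m\psi_k\|^2\le C,\tag{3.8}$$
uniformly in $\Lambda$, $m$ and $\omega$. In particular, a box $\Lambda_L(m)$ has at most $CL$ such eigenvalues.

**Two boxes.** Let $c_1$ be the constant of Proposition 3.1 for $\varepsilon=1$, and put $\sigma=\min(\gamma,c_1)/8$. Let $\Lambda=\Lambda_L(m)$ and $\Lambda'=\Lambda_L(n)$ be disjoint. We claim that, with probability at least $1-Ce^{-cL}$,
$$\text{for every }\lambda\in J_0,\text{ at least one of }\Lambda,\Lambda'\text{ is }(\sigma,\lambda)\text{-regular}.\tag{3.9}$$

Take a net in $J_0$ of mesh $e^{-4\sigma L}$. Except with exponentially small probability, $\Lambda$ is $(\gamma,\tilde\lambda)$-regular at every net point $\tilde\lambda$.

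Suppose that $\lambda\in J_0$ is at distance at least $e^{-\sigma L}$ from the spectrum of $\mathcal A_\Lambda$. Let $u$ be a solution on $\Lambda$ at $\lambda$, and let $\tilde\lambda$ be the nearest net point. Then
$$\tilde u=u+(\tilde\lambda-\lambda)(\mathcal A_\Lambda-\tilde\lambda)^{-1}u$$
is a solution at $\tilde\lambda$, and $\|\tilde u-u\|\le Ce^{-3\sigma L}\|u\|$. Thus $\Lambda$ is $(\sigma,\lambda)$-regular for large $L$.

Every remaining $\lambda\in J_0$ lies within $e^{-\sigma L}$ of one of at most $CL$ points of $J_0$. These points depend only on the cells of $\Lambda$. Condition on those cells and apply Proposition 3.1 to $\Lambda'$ at each point, with $\varepsilon=\sigma$. This proves (3.9).

**Dynamical localization.** For large $|m-n|$, take $L=\lfloor|m-n|/3\rfloor$. On the event (3.9), the eigenfunctions of any larger box containing $\Lambda$ and $\Lambda'$ satisfy
$$\sum_{\lambda_k\in J_0}\|\chi_m\psi_k\|\,\|\chi_n\psi_k\|\le C\sqrt L\,e^{-\sigma L},$$
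by (3.8) and the Cauchy–Schwarz inequality.

Let the larger box exhaust $\Omega$. Strong resolvent convergence gives
$$\|\chi_mf(\mathcal A_\omega)\chi_n\|\le C\sqrt L\,e^{-\sigma L}$$
for continuous $f$ with $|f|\le1$ supported in the interior of $J_0$. By regularity of spectral measures, the same bound holds for Borel $f$ with $|f|\le1$ that vanish outside this interior. Off the event (3.9), the norm is at most $1$. This proves (2.1) for the interior of $J_0$.

Let $\mathcal E$ be the complement of the union of these interiors over all generic $\lambda_0$. It is closed and countable. A finite covering gives (2.1) for every compact $J\subset\mathbb R\setminus\mathcal E$.

**Pure point spectrum.** Exhaust $\mathbb R\setminus\mathcal E$ by countably many compact sets $J$. By (2.1), almost surely, for each such $J$ and each $n$,
$$\sup_{|f|\le1_J}\|\chi_mf(\mathcal A_\omega)\chi_n\|\le C_{\omega,J,n}\,e^{-c_J|m|}\qquad\text{for all }m.\tag{3.10}$$
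The RAGE theorem shows that the spectrum in $\mathbb R\setminus\mathcal E$ is pure point. A countable set carries no continuous spectral measure, so the whole spectrum is pure point.

**Decay of all eigenfunctions.** Every eigenspace is finite-dimensional. To see this, choose $\lambda_0$ near the eigenvalue. The amplitudes of an eigenfunction tend to zero at infinity. Apply the first bound of Lemma 3.2 on $(0,\ell)$ and on $(-\ell,0)$, and let $\ell\to\infty$. For $\xi=(\xi^+(0),\xi^-(0))$ this gives $\|\kappa\xi\|\le C\|\xi\|$. Since $\kappa_j\to\infty$ and $\xi$ determines the eigenfunction, the claim follows.

We now use Pastur's argument [22]. For a fixed $\lambda$, the dimension of the eigenspace is the sum of the stationary nonnegative sequence $\operatorname{tr}\bigl(\chi_m1_{\{\lambda\}}(\mathcal A_\omega)\chi_m\bigr)$. It is therefore almost surely $0$ or $\infty$, and hence $0$. So almost surely the countable set $\mathcal E$ contains no eigenvalue.

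Every other eigenspace is spanned by finitely many vectors $1_{\{\lambda\}}(\mathcal A_\omega)\chi_ng$. These decay exponentially by (3.10), and local boundedness makes the decay pointwise. Theorem 2.1 is proved. ∎

## 4 Spectrum of a waveguide with random resonators

We return to the geometry of [17, Section 4]. Let $\Omega=\mathbb R\times(d_-,d_+)$, with $d_-<0<d_+$ and Dirichlet conditions. Fix a period $\varepsilon>0$, a number $R\in(0,\frac12)$ with $R\varepsilon<\min(|d_-|,d_+)$, and a thickness $d^\varepsilon\in(0,R\varepsilon)$.

The $i$-th resonator is centred at $(i\varepsilon,0)$. It consists of a disc of radius $R\varepsilon-d^\varepsilon$, in which $b=\beta_i$, and a surrounding shell of thickness $d^\varepsilon$, in which $a=\alpha_i$. Each of $a$ and $b$ equals $1$ elsewhere, and $V=0$. In [17], all pairs $(\alpha_i,\beta_i)$ equal a fixed pair $(\alpha^\varepsilon,\beta^\varepsilon)$ of positive numbers.

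**Theorem 4.1.** *Let the pairs $(\alpha_i,\beta_i)$ be i.i.d. with values in a compact subset of $(0,\infty)^2$. Assume one of the following.*

1. *They take the value $(\alpha^\varepsilon,\beta^\varepsilon)\ne(1,1)$ with probability $p\in(0,1)$, and the value $(1,1)$ otherwise.*
2. *The support of their law has nonempty interior.*

*Then, almost surely, $-\frac1b\operatorname{div}(a\nabla)$ has a complete system of exponentially decaying eigenfunctions. The bound (2.1) holds for the period cells, on compact sets that avoid a closed countable set of energies.*

*Proof.* After a dilation and a translation, we are in the setting of Section 2 with $s_0=\frac12-R$.

In case 1, the spectra in Definition 2.1 are bounded below by a positive number, by Poincaré's inequality. The resonator is therefore sign-definite: take $\lambda_*=0$ if $\alpha^\varepsilon\ne1$, and $\lambda_*=-1$ otherwise. Thus (H1) holds.

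In case 2, the support contains a segment of a ray issuing from $(1,1)$. Thus (H2) holds. ∎

Taking $f(\lambda)=1_J(\lambda)\cos(t\sqrt\lambda)$ in (2.1) shows that a wave emitted in one cell, with squared frequencies in $J$, remains exponentially confined near that cell for all time. This needs neither a narrow strip, nor a small period, nor high contrast.
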